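\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\newcommand{\real}{\mathbb R}
\newcommand{\ent}{\mathbb Z}
\newcommand{\com}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\un}{\mathbf 1}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\sD}{\mathsf D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}

\begin{document}

\title[The Rubio de Francia inequality in Banach lattices]{Characterization of the Banach lattices satisfying the Littlewood-Paley-Rubio de Francia inequality}
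\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\R$ be a family of disjoint rectangles of $\real^d$ and $S_R$ the Fourier projection onto $R$. For a Banach lattice $X$ consider the inequality
$$\Big\|\Big(\sum_{R\in\R}|S_R(f)|^2\Big)^{\frac12}\Big\|_{L_p(\real^d;X)}\le \sL_{p,d}(X)\,\|f\|_{L_p(\real^d;X)}.$$
We show that for $2<p<\infty$ it holds with a constant independent of $\R$ if and only if $X$ is $2$-convex and the dual of its $2$-concavification has the Hardy-Littlewood property. Its validity thus depends neither on $p$ nor on $d$. For smooth cutoffs we determine the best constant, for all such $p$ and all $2$-convex $X$, up to factors depending only on $d$ and the cutoff.

The proof rests on a weighted $L_2$ inequality which takes the place of Rubio de Francia's recently disproved $A_1$ conjecture. It involves an average of martingale maximal operators along random filtrations.
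\end{abstract}

\maketitle

\section{Introduction}

Xu \cite{Xu} determined the optimal orders of several best constants in the Littlewood-Paley inequalities, including that of the upper estimate for the dyadic rectangles of $\real^d$. His motivation was the vector-valued theory. There, each inequality of this kind corresponds to a martingale property of the target space: UMD for the dyadic square function, martingale type or cotype for the $g$-function. In Rubio de Francia's inequality the dyadic rectangles are replaced by arbitrary disjoint ones, and the corresponding property has not been identified in the literature. We identify it here for Banach lattices, in every dimension.

\subsection{The vector-valued inequality}

A rectangle is a product of $d$ bounded intervals. Let $\widehat{S_R(f)}=\un_R\widehat f$ and, for a family $\R$ of rectangles,
$$S^\R(f)=\Big(\sum_{R\in\R}|S_R(f)|^2\Big)^{\frac12}.$$
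Given a complex Banach lattice $X$, let $\sL_{p,d}(X)\in[0,\infty]$ be the least constant such that
$$\|S^\R(f)\|_{L_p(\real^d;X)}\le\sL_{p,d}(X)\,\|f\|_{L_p(\real^d;X)}$$
for all finite disjoint families $\R$ and all Schwartz functions $f$ with finite dimensional range in $X$. Rubio de Francia \cite{RdF} for $d=1$ and Journ\'e \cite{Journe} for $d\ge2$ proved that $\sL_{p,d}(\com)<\infty$ when $2\le p<\infty$. One says that $X$ has the property $\mathrm{LPR}_p$ if $\sL_{p,1}(X)<\infty$. This agrees with the definition by Rademacher sums used for general Banach spaces \cite{BGT}.

For $k\in\ent^d$ let $\E_k$ be the averaging operator over the dyadic rectangles with sides $2^{-k_1},\dots,2^{-k_d}$. Given Banach lattices $X$ and $Z$, let $\sD_{p,d}(X)$ and $\sM_{r,d}(Z)$ be the least constants in
\begin{align*}
\Big\|\Big(\sum_{k\in K}\E_k|f_k|^2\Big)^{\frac12}\Big\|_{L_p(\real^d;X)}&\le\sD_{p,d}(X)\,\Big\|\Big(\sum_{k\in K}|f_k|^2\Big)^{\frac12}\Big\|_{L_p(\real^d;X)},\\
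\Big\|\sup_{k\in K}\E_k|w|\Big\|_{L_r(\real^d;Z)}&\le\sM_{r,d}(Z)\,\|w\|_{L_r(\real^d;Z)}.
\end{align*}
Here $K\subset\ent^d$ is any finite set, and $f_k$, $w$ are dyadic step functions of bounded support. Fubini's theorem gives
\begin{equation}\label{iterate}
\sM_{r,1}(Z)\le\sM_{r,d}(Z)\le\sM_{r,1}(Z)^d.
\end{equation}
The lattice $Z$ has the \emph{Hardy-Littlewood property} if $\sM_{r,1}(Z)<\infty$. This does not depend on $r\in(1,\infty)$, and it implies the corresponding weak type $(1,1)$ inequality \cite{GMT}. (That paper uses all intervals; the dyadic form is equivalent by comparison with two shifted grids.)

A $2$-convex lattice $X$ can be renormed so that its $2$-convexity constant is $1$, and we always do so. Its $2$-concavification $X_{(2)}$ is then the Banach lattice with norm $\big\||g|^{1/2}\big\|_X^2$. See \cite{LT} for these notions. The symbol $A\les_\alpha B$ stands for $A\le C_\alpha B$, and $\approx_\alpha$ for the two-sided estimate.

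\begin{thm}\label{main}
Let $X$ be a Banach lattice, $2<p<\infty$ and $d\ge1$. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $\sL_{p,d}(X)<\infty$;
\item $X$ is $2$-convex and $(X_{(2)})^*$ has the Hardy-Littlewood property;
\item $\sD_{p,1}(X)<\infty$.
\end{enumerate}
In particular, for Banach lattices $\mathrm{LPR}_p$ is independent of $p\in(2,\infty)$, and it implies the inequality for arbitrary rectangles in all dimensions.
\end{thm}

For smooth cutoffs the equivalence is quantitative. Fix a $C^\infty$ function $m$ supported in $[-\frac12,\frac12]^d$ with $\int m\ne0$. If $R$ has center $c$ and sides $\ell=(\ell_1,\dots,\ell_d)$, let $T_R$ be the Fourier multiplier with symbol $m((\xi-c)/\ell)$. Products and quotients of vectors are taken coordinatewise. Put
$$G^\R(f)=\Big(\sum_{R\in\R}|T_R(f)|^2\Big)^{\frac12},$$
and define $\sL^m_{p,d}(X)$ like $\sL_{p,d}(X)$, with $G^\R$ in place of $S^\R$.

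\begin{thm}\label{constants}
Let $X$ be a $2$-convex Banach lattice, $2<p<\infty$ and $r=\frac p{p-2}$. Then
$$\sL^m_{p,d}(X)\approx_{d,m}\sD_{p,d}(X)=\sM_{r,d}\big((X_{(2)})^*\big)^{\frac12}\quad\text{and}\quad\sD_{p,d}(X)\les_d\sL_{p,d}(X).$$
\end{thm}

\begin{cor}\label{order}
If $X\ne\{0\}$ satisfies the conditions of Theorem~\ref{main}, then $\sL^m_{p,d}(X)\approx_{X,d,m}p^{\frac d2}$ for $3\le p<\infty$.
\end{cor}

\begin{rk}
A lattice is UMD exactly when it and its dual have the Hardy-Littlewood property \cite{Bourgain,RdF86}. So (ii) is one half of the requirement that $X_{(2)}$ be UMD. The latter forces $X$ to be $s$-convex for some $s>2$, while (ii) does not: it holds for $X=\ell_2$, for instance. On the other hand, (ii) is a restriction even among mixed norm spaces. Indeed, $\ell_\infty(\ell_2)$, which corresponds to $X=\ell_2(\ell_4)$, fails the Hardy-Littlewood property \cite{NVW}.
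\end{rk}

We do not treat $p=2$, and we do not determine the order of $\sL_{p,d}(X)$ for sharp cutoffs. Our proofs use the lattice structure throughout, so the following question from \cite{PSX} is answered here only for lattices.

\begin{problem}
Is $\mathrm{LPR}_p$ independent of $p\in(2,\infty)$ for every Banach space?
\end{problem}

\noindent{\bf Historical comments.}
\begin{enumerate}[(i)]
\item The property $\mathrm{LPR}_p$ was introduced by Berkson, Gillespie and Torrea \cite{BGT}. It implies UMD and type $2$. Hyt\"onen, Torrea and Yakubovich \cite{HTY} showed that these two conditions characterize the inequality for intervals of equal length.
\item The closest earlier result is due to Potapov, Sukochev and Xu \cite{PSX}: a lattice $X$ has $\mathrm{LPR}_p$ for $2<p<\infty$ if $X_{(2)}$ is UMD. They also proved that $\mathrm{LPR}_q$ implies $\mathrm{LPR}_p$ for $p\ge q$. See \cite{ALV} for weighted extensions, and \cite{Tsel,CH} for Walsh and Vilenkin systems.
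\item Condition (ii) appears in the work of van Neerven, Veraar and Weis \cite{NVW} on the $R$-boundedness of stochastic convolutions.
\item The main point of the present article is the implication (ii)$\Rightarrow$(i), together with the upper estimate in Theorem~\ref{constants}. The converse estimates are easier. They come from the classical averaging identity for congruent intervals.
\end{enumerate}

\subsection{The weighted inequality}

Let $M$ be the strong maximal operator on $\real^d$; for $d=1$ it is the Hardy-Littlewood operator. Rubio de Francia \cite{RdF} conjectured that for $d=1$
\begin{equation}\label{A1}
\int S^\R(f)^2w\les_K\int|f|^2w\quad\text{whenever }Mw\le Kw.
\end{equation}
By duality and his iteration algorithm, \eqref{A1} would give (ii)$\Rightarrow$(i) at once. But \eqref{A1} is false \cite{SS,Krol}. By \cite{SS} it fails for smooth cutoffs too, and also when an iterate of $M$ is applied to the weight on the right.

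In section~\ref{sec:N} we construct a larger sublinear operator $\N$ for which the conjecture becomes true. Although it is not pointwise comparable to $M$, it has the same norm as $M$ on lattice-valued $L_r$-spaces, up to a dimensional factor. A weight is a nonnegative locally integrable function.

\begin{thm}\label{weighted}
Let $w$ be a weight and $f$ a Schwartz function on $\real^d$.
\begin{enumerate}[\rm(i)]
\item $Mw\les_d\N w$. For every finite dimensional Banach lattice $Z$ and $1<r<\infty$, the operator $\N$, acting on each coordinate, has norm at most $12^d\,\sM_{r,d}(Z)$ on $L_r(\real^d;Z)$.
\item If $\R$ is a countable family of rectangles with $\sum_{R\in\R}\un_R\le B$ a.e., then
$$\int G^\R(f)^2w\les_{d,m}B\int|f|^2\,\N w.$$
\item If $\N w\le Kw$ a.e., then for every disjoint family $\R$
$$\int S^\R(f)^2w\les_{d,K}\int|f|^2w.$$
\end{enumerate}
\end{thm}

\noindent{\bf Historical comments.}
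\begin{enumerate}[(i)]
\item Rubio de Francia \cite{RdF} proved the $L_p(w)$ inequality for $p>2$ and $w\in A_{p/2}$. Di Plinio, Fl\'orez-Amatriain, Parissis and Roncal \cite{DFPR} proved \eqref{A1} in the Walsh model, where wave packets have no tails, and for even decreasing weights. Inequalities involving Orlicz maximal operators are studied in \cite{FA}.
\item The passage from smooth to sharp cutoffs is Rubio de Francia's, and the discretization by tiles is as in \cite{Lacey}. Pairing distant dyadic intervals to form a new filtration is an idea of Figiel \cite{Figiel}. The use of randomness recalls the random grids of \cite{NTV}, and bounding a hitting probability by a second moment is standard in percolation \cite{Lyons}. What is new is their combination, Lemma~\ref{hitting}, which controls the tails of the wave packets in all parameters at once.
\item For $X=\com$ we obtain a proof of Journ\'e's theorem that uses neither product BMO nor his covering lemma.
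\end{enumerate}

\section{A randomized maximal operator}\label{sec:N}

We start on $\real$. For $\alpha\in\{0,1\}$ and $k\in\ent$ let
$$\D^\alpha_k=\Big\{2^{-k}\big(j+(-1)^k\tfrac\alpha3+[0,1)\big):j\in\ent\Big\},\qquad
\Q_k=\Big\{2^{-k}\big[\tfrac j3,\tfrac{j+1}3\big):j\in\ent\Big\}.$$
Each interval of $\D^\alpha_k$ is the union of two intervals of $\D^\alpha_{k+1}$, and of three intervals of $\Q_k$. For $Q\in\Q=\bigcup_k\Q_k$ with center $c_Q$ define the polynomial
$$\rho_Q(x)=1+\frac{(x-c_Q)^2}{|Q|^2}.$$

Let $\omega=(t^\alpha_l,y^\alpha_l)_{\alpha\in\{0,1\},\,l\in\ent}$ be a family of independent fair bits. A pair of integers $n<k$ is an \emph{$\alpha$-gap} if $t^\alpha_n=t^\alpha_k=1$ and $t^\alpha_l=0$ for $n<l<k$.

Let $(n,k)$ be an $\alpha$-gap. An interval $I\in\D^\alpha_k$ is determined by its ancestor in $\D^\alpha_n$ and by the word in $\{0,1\}^{k-n}$ that records the successive left or right choices. Its \emph{partner} $I^*\in\D^\alpha_k$ has the same ancestor, and its word is obtained by adding $(y^\alpha_{n+1},\dots,y^\alpha_k)$ modulo $2$. Thus $I^{**}=I$. If $x\in I$, the three intervals of $\Q_k$ contained in $I^*$ are said to be \emph{visible} from $x$. Let $\V_\omega(x)$ be the set of all intervals visible from $x$, through any gap of either grid.

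On $\real^d$ we take products. For $k\in\ent^d$ let $\Q_k$ consist of the rectangles $R=Q_1\times\dots\times Q_d$ with $Q_i\in\Q_{k_i}$, and again write $\Q=\bigcup_k\Q_k$. Take independent copies $\omega=(\omega_1,\dots,\omega_d)$, and let $R\in\V_\omega(x)$ mean that $Q_i\in\V_{\omega_i}(x_i)$ for all $i$. With $\la w\ra_R$ the mean of $w$ on $R$, define
\begin{equation}\label{defN}
M_\omega w(x)=\sup_{R\in\V_\omega(x)}\la|w|\ra_R,\qquad \N w(x)=\int M_\omega w(x)\,d\Prob(\omega).
\end{equation}
The function $M_\omega w(x)$ is jointly measurable, and $\N$ is monotone, homogeneous and countably subadditive on nonnegative functions.

\begin{lem}\label{bounded}
For every $\omega$ and every finite dimensional Banach lattice $Z$,
$$\|M_\omega w\|_{L_r(\real^d;Z)}\le12^d\,\sM_{r,d}(Z)\,\|w\|_{L_r(\real^d;Z)}.$$
\end{lem}

\begin{proof}
By monotone convergence we may use only finitely many gaps. First let $d=1$. For an $\alpha$-gap $(n,k)$ let $\mathcal G^\alpha_{n,k}$ be the $\sigma$-algebra with atoms $I\cup I^*$, $I\in\D^\alpha_k$. These atoms all have the same measure, which is $2^{1-k}$ or $2^{-k}$. Moreover,
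$$\sigma(\D^\alpha_n)\subset\mathcal G^\alpha_{n,k}\subset\sigma(\D^\alpha_k).$$
Distinct $\alpha$-gaps do not overlap, so for fixed $\alpha$ these $\sigma$-algebras form a finite chain. Match the atoms of the coarsest one with the standard dyadic intervals of the same measure, then match the atoms of the next one inside each of them, and so on. This produces a measure preserving piecewise translation of $\real$ which carries the chain to a part of the standard dyadic filtration.

An interval $Q$ visible from $x$ through this gap lies in the atom of $\mathcal G^\alpha_{n,k}$ containing $x$, and that atom has measure at most $6|Q|$. Hence, for general $d$, $M_\omega w$ is at most $6^d$ times the sum over $(\alpha_1,\dots,\alpha_d)\in\{0,1\}^d$ of the maximal functions of $|w|$ relative to the products of the corresponding chains. The product of the above rearrangements shows that each of these $2^d$ maximal operators has norm at most $\sM_{r,d}(Z)$.
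\end{proof}

For $R=Q_1\times\dots\times Q_d\in\Q$ and $E\subset\{1,\dots,d\}$ write $R_E=(Q_i)_{i\in E}$. If $V=R_E$, set $\rho_V(x)=\prod_{i\in E}\rho_{Q_i}(x_i)$. For $E=\emptyset$ there is a single $V$, and $\rho_V=1$. For $E=\{1,\dots,d\}$ we simply write $\rho_R$. Given $\C\subset\Q$, let
$$\pi_\C(x)=\Prob\big(\V_\omega(x)\cap\C\ne\emptyset\big).$$
The next lemma is the key to the article.

\begin{lem}\label{hitting}
Let $\C\subset\Q$ be finite, $(u_R)_{R\in\C}\subset\com$ and $x\in\real^d$. Then
$$\Big|\sum_{R\in\C}u_R\Big|^2\les_d\pi_\C(x)\sum_{E\subset\{1,\dots,d\}}\sum_V\rho_V(x)^2\,\Big|\sum_{R\in\C,\;R_E=V}u_R\Big|^2.$$
In particular, $\pi_{\{R\}}(x)\gtrsim_d\rho_R(x)^{-2}$.
\end{lem}

\begin{proof}
Let first $d=1$, and fix $x$. For $Q\in\Q_k$ take a closed interval $H\supset Q\cup\{x\}$ of length $2^{-k}+|x-c_Q|$. Let $n$ satisfy $2^{-n}/6\le|H|<2^{-n}/3$. The endpoints of $\D^0_n$ are at distance at least $2^{-n}/3$ from those of $\D^1_n$. So we can fix $\alpha$ such that $H$ lies in an interval of $\D^\alpha_n$. The integer $j=k-n$ satisfies
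$$j\ge1,\qquad 2^j\le6\Big(1+\frac{|x-c_Q|}{3|Q|}\Big)\le7\rho_Q(x)^{\frac12}.$$
Let $A_Q$ be the event that $(n,k)$ is an $\alpha$-gap and that $Q$ is visible from $x$ through it. This event prescribes exactly the bits $t^\alpha_n,\dots,t^\alpha_k$ and $y^\alpha_{n+1},\dots,y^\alpha_k$. Its probability is therefore $p_Q=2^{-2j-1}$.

Let $\alpha',n',k'$ be the data attached to another interval $Q'$. Write $Q'\sim Q$ if $\alpha'=\alpha$ and $[n',k']\cap[n,k]\ne\emptyset$. If $Q'\not\sim Q$, the events $A_Q$ and $A_{Q'}$ are independent. For every $\omega$, at most $j+2$ $\alpha$-gaps meet $[n,k]$, and each makes three intervals visible. Thus
$$\sum_{Q'\sim Q}\un_{A_{Q'}}\le3(j+2).$$
The covariances $c_{QQ'}=\Prob(A_Q\cap A_{Q'})-p_Qp_{Q'}$ consequently satisfy
$$\sum_{Q'}|c_{QQ'}|\le\sum_{Q'\sim Q}\big(\Prob(A_Q\cap A_{Q'})+p_Qp_{Q'}\big)\le6(j+2)p_Q.$$
Put $\zeta_Q=\un_{A_Q}/p_Q$, which has mean $1$. For finitely supported $(u_Q)$, the symmetry of $c_{QQ'}$ gives
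\begin{align*}
\int\Big|\sum_Qu_Q\zeta_Q\Big|^2d\Prob
&=\Big|\sum_Qu_Q\Big|^2+\sum_{Q,Q'}\frac{u_Q\overline{u_{Q'}}}{p_Qp_{Q'}}\,c_{QQ'}\\
&\le\Big|\sum_Qu_Q\Big|^2+\sum_Q\frac{|u_Q|^2}{p_Q^2}\sum_{Q'}|c_{QQ'}|\\
&\le\Big|\sum_Qu_Q\Big|^2+C\sum_Q\rho_Q(x)^2|u_Q|^2.
\end{align*}
In the last step we used $(j+2)/p_Q\les16^j\les\rho_Q(x)^2$. In other words, on any finite set of intervals the Gram matrix $\Gamma$ of the $\zeta_Q$ satisfies
\begin{equation}\label{gram}
0\le\Gamma\le U+C\Lambda,
\end{equation}
where all entries of $U$ equal $1$ and $\Lambda$ is diagonal with entries $\rho_Q(x)^2$.

For general $d$, apply this construction at each $x_i$ and put $\zeta_R=\prod_i\zeta_{Q_i}(\omega_i)$. The random variable $\Xi=\sum_{R\in\C}u_R\zeta_R$ has mean $\sum_Ru_R$, and it vanishes unless $\V_\omega(x)$ meets $\C$. By the Cauchy-Schwarz inequality,
$$\Big|\sum_{R\in\C}u_R\Big|^2\le\pi_\C(x)\int|\Xi|^2d\Prob.$$
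By independence, the Gram matrix of the $\zeta_R$ is a principal submatrix of $\Gamma_1\otimes\dots\otimes\Gamma_d$. Tensor products preserve the order of positive matrices, so \eqref{gram} bounds this product by $\bigotimes_i(U_i+C\Lambda_i)$. Expand it. The term with $\Lambda_i$ for $i\in E$ and $U_i$ for $i\notin E$ has the quadratic form
$$\sum_V\rho_V(x)^2\Big|\sum_{R_E=V}u_R\Big|^2.$$
Summing over $E$ proves the lemma.
\end{proof}

\begin{rk}
For $d=1$ the operator $\N$ has a deterministic majorant. If $Q\in\Q_k$ is visible from $x$ through a gap of length $j$, then $2^{j-k}\ge|x-c_Q|$. Summing $2^{-2j-1}$ over these $j$ and over both grids gives $\pi_{\{Q\}}(x)\les\rho_Q(x)^{-1}$. Hence, for a weight $w$,
$$\N w(x)\les\inf_{t>0}\Big\{t+\sum_{Q\in\Q}\frac{(\la w\ra_Q-t)_+}{\rho_Q(x)}\Big\}.$$
So the $A_1$ conjecture is true for the weights that dominate this truncated Marcinkiewicz sum, up to a constant factor.
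\end{rk}

\section{Proof of Theorem~\ref{weighted}}

\subsection{Proof of (i)}
The norm estimate follows from Lemma~\ref{bounded} and Minkowski's inequality.

Let $P$ be a rectangle containing $x$. Choose $k\in\ent^d$ with $2^{-k_i}/3\le|P_i|<2^{1-k_i}/3$. Then $P$ meets at most $3^d$ rectangles $R\in\Q_k$, and each of them satisfies $|R|\le|P|$ and $\rho_R(x)\le8^d$. By Lemma~\ref{hitting},
$$\N w(x)\ge\pi_{\{R\}}(x)\la w\ra_R\gtrsim_d\la w\ra_R$$
for each of them. Therefore $\la w\ra_P\les_d\N w(x)$.

\subsection{Proof of (ii)}
We may assume that $\R$ is finite. We denote its elements by $J$ and keep the letter $R$ for spatial rectangles. For $J=J_1\times\dots\times J_d$ define $k(J)\in\ent^d$ by $2^{k_i}\le|J_i|<2^{k_i+1}$. A \emph{tile} is a pair $\tau=(J,R)$ with $J\in\R$ and $R\in\Q_{k(J)}$.

\begin{lem}\label{bessel}
For each tile $\tau=(J,R)$ let $\psi_\tau$ be a function with spectrum in $\overline J$ such that $|\psi_\tau|\le|R|^{-1/2}\rho_R^{-1}$. Then for finitely supported $(b_\tau)$
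$$\Big\|\sum_\tau b_\tau\psi_\tau\Big\|_2^2\les_dB\sum_\tau|b_\tau|^2.$$
\end{lem}

\begin{proof}
By Plancherel's theorem the left side is at most $B\sum_J\|\sum_Rb_{(J,R)}\psi_{(J,R)}\|_2^2$. Since $\sum_{R\in\Q_k}\rho_R^{-1}\les_d1$, the Cauchy-Schwarz inequality gives
$$\Big|\sum_Rb_{(J,R)}\psi_{(J,R)}\Big|^2\les_d\sum_R|b_{(J,R)}|^2\,|R|^{-1}\rho_R^{-1}.$$
Now integrate, using $\int\rho_R^{-1}=\pi^d|R|$.
\end{proof}

Let $\varphi_J$ be the convolution kernel of $T_J$. For a tile $\tau=(J,R)$ choose $y_\tau\in\overline R$ at which $|T_J(f)|$ attains its maximum on $\overline R$, and put
$$\phi_\tau(x)=|R|^{\frac12}\,\overline{\varphi_J(y_\tau-x)},\qquad a_\tau=\int f\,\overline{\phi_\tau}=|R|^{\frac12}\,T_J(f)(y_\tau).$$
The spectrum of $\phi_\tau$ lies in $\overline J$. The sides of $J$ and $R$ satisfy $\frac13\le|J_i||Q_i|<\frac23$, and the inverse Fourier transform of $m$ is a Schwartz function. Hence
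\begin{equation}\label{decay}
|\phi_\tau|\les_{d,m}|R|^{-\frac12}\rho_R^{-2}.
\end{equation}
By the choice of $y_\tau$,
\begin{equation}\label{discrete}
\int G^\R(f)^2w\le\sum_{\tau=(J,R)}\la w\ra_R\,|a_\tau|^2.
\end{equation}

We claim that for every $\C\subset\Q$
\begin{equation}\label{carleson}
\Sigma:=\sum_{\tau=(J,R),\;R\in\C}|a_\tau|^2\les_{d,m}B\int|f|^2\,\pi_\C.
\end{equation}
Since $\pi_\C$ increases with $\C$, we may assume that $\C$ is finite and nonempty. Then $\Sigma$ is a finite sum and $\pi_\C>0$ everywhere. Let
$$u_R=\sum_{J:\;R\in\Q_{k(J)}}a_{(J,R)}\phi_{(J,R)},\qquad u=\sum_{R\in\C}u_R.$$
We have $\Sigma=\int f\bar u$, so
\begin{equation}\label{CS}
\Sigma^2\le\int|f|^2\pi_\C\cdot\int\frac{|u|^2}{\pi_\C}.
\end{equation}
Apply Lemma~\ref{hitting} at each $x$ to the numbers $u_R(x)$ and integrate:
$$\int\frac{|u|^2}{\pi_\C}\les_d\sum_E\sum_V\Big\|\sum_{\tau=(J,R),\;R\in\C,\;R_E=V}a_\tau\,\rho_V\phi_\tau\Big\|_2^2.$$
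As $\rho_V$ is a polynomial, the spectrum of $\rho_V\phi_\tau$ still lies in $\overline J$. When $R_E=V$ we have $\rho_V\le\rho_R$, so \eqref{decay} gives $|\rho_V\phi_\tau|\les_{d,m}|R|^{-1/2}\rho_R^{-1}$. Thus Lemma~\ref{bessel} applies to each term. For fixed $E$, every tile occurs for exactly one $V$. It follows that
$$\int\frac{|u|^2}{\pi_\C}\les_{d,m}B\,\Sigma.$$
Together with \eqref{CS}, this proves \eqref{carleson}.

Now take $\C=\{R\in\Q:\la w\ra_R>\lambda\}$. Then $\pi_\C(x)=\Prob(M_\omega w(x)>\lambda)$. Integrating \eqref{carleson} over $\lambda>0$ and recalling \eqref{defN}, we obtain
$$\sum_{\tau=(J,R)}\la w\ra_R|a_\tau|^2\les_{d,m}B\int|f(x)|^2\int_0^\infty\Prob(M_\omega w(x)>\lambda)\,d\lambda\,dx=B\int|f|^2\,\N w.$$
In view of \eqref{discrete}, this is (ii).

\subsection{Proof of (iii)}
We may assume that $w\ne0$ and $f\in L_2(w)$. By (i), $Mw\les_dKw$. So $w$ satisfies the $A_2$ condition over rectangles, with a constant $\les_dK$.

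We use two classical facts about such weights (Kurtz \cite{Kurtz}). Let $\Delta$ be the partition of $\real^d$ into products of the intervals $\pm[2^l,2^{l+1})$. Then, for $g\in L_2\cap L_2(w)$ and every rectangle $J$,
\begin{equation}\label{kurtz}
\|g\|_{L_2(w)}\les_{d,K}\|S^\Delta(g)\|_{L_2(w)},\qquad\|S_J(g)\|_{L_2(w)}\les_{d,K}\|g\|_{L_2(w)}.
\end{equation}
Modulations are isometries of $L_2(w)$, and coordinatewise dilations preserve the $A_2$ constant. So the first estimate also holds for any partition $a+h\Delta$ with $a\in\real^d$ and $h\in(0,\infty)^d$.

Bisect each side of $R\in\R$. Let $R'$ be one of the $2^d$ pieces, $h$ its sides, and $a$ its vertex in common with $R$. Up to a null set, $R'$ is the union of the rectangles $J\in a+h\Delta$ with sides
$$J_i=a_i\pm h_i[2^{-l_i},2^{1-l_i}),\qquad l_i\ge1,$$
where the sign points into $R$. The concentric double $2J$ has sides $a_i\pm h_i[2^{-l_i-1},5\cdot2^{-l_i-1})$. It lies in $R$, and for fixed $R'$ these doubles overlap at most $3^d$ times. Let $\mathcal J$ be the family of all $J$ obtained from all $R$ and $R'$. Since $\R$ is disjoint, $\sum_{J\in\mathcal J}\un_{2J}\le6^d$.

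Take $m=1$ on $[-\frac14,\frac14]^d$, so that $S_J=S_JT_{2J}$. Apply the first estimate of \eqref{kurtz} to each $S_{R'}(f)$, the second to each $T_{2J}(f)$, and then (ii):
$$\int S^\R(f)^2w\les_{d,K}\sum_{J\in\mathcal J}\|S_J(f)\|^2_{L_2(w)}\les_{d,K}\sum_{J\in\mathcal J}\|T_{2J}(f)\|^2_{L_2(w)}\les_d\int|f|^2\N w.$$
Since $\N w\le Kw$, the theorem is proved. \qed

\section{Proofs of Theorem~\ref{main}, Theorem~\ref{constants} and Corollary~\ref{order}}

Whenever $X$ is $2$-convex we write
$$Y=X_{(2)},\qquad Z=Y^*,\qquad q=\frac p2,\qquad r=q'.$$
Then $\|f\|^2_{L_p(X)}=\big\||f|^2\big\|_{L_q(Y)}$, and $\sD_{p,d}(X)^2$ is the least $C$ such that
$$\Big\|\sum_k\E_kg_k\Big\|_{L_q(Y)}\le C\,\Big\|\sum_kg_k\Big\|_{L_q(Y)}$$
for finite families of positive step functions. Step functions on a fixed finite partition form a space $\ell_q^N(Y)$, and $Y(\ell_1^n)^*=Z(\ell_\infty^n)$ by \cite[Section~1.d]{LT}. Duality therefore gives
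\begin{equation}\label{dual}
\sD_{p,d}(X)^2=\sM_{r,d}(Z).
\end{equation}

We first work with a finite dimensional $X$, that is, with $\com^n$ under a norm depending monotonically on the moduli of the coordinates. Elements of $L_q(Y)$ and $L_r(Z)$ are then functions on $\real^d\times\{1,\dots,n\}$, and $\la\cdot,\cdot\ra$ denotes the integral of their product.

\begin{lem}\label{lower}
If $X$ is finite dimensional and $2$-convex, then
$$\sD_{p,d}(X)\les_{d,m}\sL^m_{p,d}(X)\quad\text{and}\quad\sD_{p,d}(X)\les_d\sL_{p,d}(X).$$
\end{lem}

\begin{proof}
We allow $m$ to be the indicator function of the unit cube as well, in which case $T_R=S_R$. Let $\sL$ be the relevant constant and $\varphi$ the inverse Fourier transform of $m$. Since $\varphi$ is continuous and $\varphi(0)\ne0$, there are $c,\delta>0$ with $|\varphi|^2\ge c$ on $[-\delta,\delta]^d$.

Fix a finite $K\subset\ent^d$ and $w\ge0$ in the unit ball of $L_r(Z)$. Choose $g\ge0$ in the unit ball of $L_q(Y)$ that norms $\sup_{k\in K}\E_kw$. Partition $\real^d\times\{1,\dots,n\}$ into sets $A_k$ on which $\E_kw$ attains this supremum, and let $f_k=\sqrt g\,\un_{A_k}$. Then
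\begin{equation}\label{linearize}
\Big\|\sup_{k\in K}\E_kw\Big\|_{L_r(Z)}=\sum_k\la|f_k|^2,\E_kw\ra\le\Big\|\sum_k\E_k|f_k|^2\Big\|_{L_q(Y)}.
\end{equation}
Given $\eta>0$, take $X$-valued Schwartz functions $h_k$ with compact spectrum such that $\|h_k-f_k\|_{L_p(X)}\le\eta$.

Let $\ell_k=(\delta2^{k_1},\dots,\delta2^{k_d})$ and let $|\ell_k|$ be the product of its coordinates. Let $R_k(\xi)$ be the half-open rectangle with center $\xi$ and sides $\ell_k$. Then
$$T_{R_k(\xi)}(h_k)(x)=|\ell_k|\int\varphi(\ell_kz)\,h_k(x-z)\,e^{2\pi{\rm i}\xi\cdot z}\,dz.$$
Plancherel's theorem in $\xi$ yields, in each coordinate of $X$,
\begin{equation}\label{fejer}
\begin{split}
\int_{[0,1)^d}\sum_{j\in\ent^d}\big|T_{R_k(\ell_k(j+\theta))}(h_k)(x)\big|^2d\theta
&=|\ell_k|\int|\varphi(\ell_kz)|^2|h_k(x-z)|^2dz\\
&\ge c\,\delta^d\,\E_k|h_k|^2(x).
\end{split}
\end{equation}

Take a closed ball $\Omega$ containing, for every $k\in K$, all the $R_k(\xi)$ whose closure meets the spectrum of $h_k$. Choose $N_k\in\real^d$ such that the balls $N_k+\Omega$ are disjoint, and set
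$$f(x)=\sum_{k\in K}e^{2\pi{\rm i}N_k\cdot x}\,h_k(x).$$
The $f_k$ have disjoint supports in $\real^d\times\{1,\dots,n\}$, so $\|f\|_{L_p(X)}\le1+|K|\eta$. For each $\theta$ let $\R_\theta$ consist of the rectangles $N_k+R_k(\ell_k(j+\theta))$ that are contained in $N_k+\Omega$. This is a finite disjoint family, and
$$G^{\R_\theta}(f)^2=\sum_{k\in K}\sum_{j\in\ent^d}\big|T_{R_k(\ell_k(j+\theta))}(h_k)\big|^2.$$
Average over $\theta$. By \eqref{fejer} and the triangle inequality in $L_q(Y)$,
$$c\,\delta^d\,\Big\|\sum_k\E_k|h_k|^2\Big\|_{L_q(Y)}\le\sL^2(1+|K|\eta)^2.$$
Letting $\eta\to0$, we conclude by \eqref{linearize} and \eqref{dual}.
\end{proof}

We now explain the reduction to finite dimensions. If $X$ is not $\sigma$-complete, it contains a disjoint sequence equivalent to the basis of $c_0$ \cite[Theorem~1.a.5]{LT}. As $\ell_1$ fails the Hardy-Littlewood property \cite{GMT}, \eqref{dual} gives $\sD_{p,d}(\ell_\infty^n)\to\infty$. By Lemma~\ref{lower}, the three constants $\sD_{p,d}(X)$, $\sL_{p,d}(X)$ and $\sL^m_{p,d}(X)$ are then infinite.

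If $X$ is $\sigma$-complete, Freudenthal's spectral theorem shows that any finite subset of $X$ can be approximated inside one finite dimensional sublattice. Each of the three constants is then the supremum of the same constant over these sublattices. So in all cases it suffices to prove, for finite dimensional $X$, estimates that do not depend on the dimension of $X$.

\begin{proof}[Proof of Theorem~\ref{constants}]
By \eqref{dual} and Lemma~\ref{lower}, only the upper bound for $\sL^m_{p,d}(X)$ remains. Let $X$ be finite dimensional, $\R$ disjoint, and $w\ge0$ in the unit ball of $L_r(Z)$. Applying Theorem~\ref{weighted}~(ii) in each coordinate, and then (i), we get
$$\la G^\R(f)^2,w\ra\les_{d,m}\la|f|^2,\N w\ra\le12^d\,\sM_{r,d}(Z)\,\|f\|^2_{L_p(X)}.$$
The supremum of the left side over $w$ is $\|G^\R(f)\|^2_{L_p(X)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(ii)$\Leftrightarrow$(iii). In view of \eqref{dual}, we need only check that (iii) implies $2$-convexity. Let $x_1,\dots,x_n\in X$ be nonzero with $\sum_j\|x_j\|^2=1$. After a small perturbation, the numbers $\|x_j\|^2$ are dyadic rationals. Partition $[0,1)$ into intervals $I_j$ of these lengths. Testing (iii) with $K=\{0\}$ and $f_0=\sum_j\un_{I_j}x_j/\|x_j\|$ gives
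$$\Big\|\Big(\sum_j|x_j|^2\Big)^{\frac12}\Big\|_X\le\sD_{p,1}(X).$$

(i)$\Rightarrow$(ii). Use functions $f(x_1)h(x_2,\dots,x_d)$, where $h$ is scalar with spectrum in a cube $P$, and rectangles $I\times P$. This shows that $\sL_{p,1}(X)\le\sL_{p,d}(X)$. So $X$ has $\mathrm{LPR}_p$. It therefore has type $2$ \cite{HTY}, and is $2$-convex. Theorem~\ref{constants} and \eqref{iterate} now give $\sM_{r,1}(Z)<\infty$.

(ii)$\Rightarrow$(i). By \eqref{dual} and \eqref{iterate}, the number $A=12^d\,\sD_{p,d}(X)^2$ is finite. Replace $X$ by any of its finite dimensional sublattices, keeping the same $A$. By \eqref{dual} and Theorem~\ref{weighted}~(i), $\N$ has norm at most $A$ on the corresponding space $L_r(Z)$. Given $w\ge0$ in the unit ball of $L_r(Z)$, we apply Rubio de Francia's algorithm:
$$v=\sum_{n\ge0}(2A)^{-n}\N^nw.$$
Then $w\le v$, $\|v\|_{L_r(Z)}\le2$ and $\N v\le2Av$. Theorem~\ref{weighted}~(iii) applies to each coordinate of $v$, with $K=2A$. Thus, for every disjoint family $\R$,
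$$\la S^\R(f)^2,w\ra\le\la S^\R(f)^2,v\ra\les_{d,A}\la|f|^2,v\ra\le2\|f\|^2_{L_p(X)}.$$
Taking the supremum over $w$, we bound $\sL_{p,d}$ of the sublattice in terms of $d$ and $A$ alone. Hence $\sL_{p,d}(X)<\infty$.

The last assertion of the theorem holds because (ii) involves neither $p$ nor $d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{order}]
For $p\ge3$ we have $1<r\le3$ and $r'=p/2$. The maximal operator of $Z$ is of weak type $(1,1)$ and is bounded on $L_4(\real;Z)$. By Marcinkiewicz interpolation, $\sM_{r,1}(Z)\les_Zr'$. So \eqref{iterate} gives $\sM_{r,d}(Z)\les_{Z,d}p^d$.

Conversely, test the maximal inequality on $w=\un_{[0,1)^d}\,z$ with $z\in Z$ positive and nonzero. This gives
$$\sM_{r,d}(Z)\ge\Big(\sum_{n\ge1}2^{n-1}2^{-nr}\Big)^{\frac dr}\gtrsim_dp^d.$$
The corollary now follows from Theorem~\ref{constants}.
\end{proof}

\end{document}
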